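\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The SAK principle in arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fefferman's SAK principle predicts that the lowest eigenvalue of a nonnegative
operator is governed by the maxima of its symbol on canonical images of the unit
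cube. The theory of Fefferman and Phong applies to symbols of order two. We prove
the prediction, with an arbitrarily small loss in the exponent, for the operators
$p(D)+q(x)$, where $p$ and $q$ are nonnegative polynomials of \emph{any degree} in
\emph{any dimension}, and for a larger class which contains magnetic operators.
No ellipticity or nondegeneracy is assumed. When $p$ and $q$ are confining, we
deduce that the lowest eigenvalue of $p(hD)+q(x)$ is $h^{\gamma+o(1)}$, where
$\gamma$ is the largest value taken on $p+q$ by a real Poisson valuation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ and $q$ be nonnegative polynomials on $\R^d$, and let $D=-i\partial/\partial x$.
Endow the space $\R^{2d}$ of points $z=(x,\xi)$ with the form
$\omega=\sum d\xi_j\wedge dx_j$, and denote by $\pi$ the projection $z\mapsto x$.
According to the \emph{SAK principle} \cite{F 83}, the bottom of the spectrum of
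$p(D)+q(x)$ should have the size of:
$$\inf_\chi\ \max_{\chi(Q)}\ \bigl(p(\xi)+q(x)\bigr),\qquad Q:=[-1/2,1/2]^{2d},$$
where $\chi$ varies among the canonical maps satisfying suitable estimates.

Fefferman and Phong proved results of this kind for Schr\"odinger operators and for
nonnegative symbols of order two (\cite{FP 79}, \cite{FP 81}, \cite{F 83}). In
semiclassical terms, the restriction on the order means that the spectrum of
$p(hD)+q(x)$ is seen only down to the level $h^2$. But when both $p$ and $q$ are
degenerate, the lowest eigenvalue may be an arbitrarily high power of $h$. Our aim
is to prove the principle for these operators with no restriction on the order.

We work with a larger class. Fix an integer $m\geq\max(d,2)$ and a large number $R$.
Call \emph{elementary} the following unitary operators $U$, each of which comes with
a polynomial canonical map $\kappa_U$:

\begin{itemize}
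\item the Fourier transform $\F_j$ in the variable $x_j$, with the map
  $(x_j,\xi_j)\mapsto(\xi_j,-x_j)$, and its inverse, with the inverse map;
\item the multiplication by $e^{iS}$, where $S$ is a real polynomial of degree at most
  $m$ with coefficients bounded by $R$, with the map $(x,\xi)\mapsto(x,\xi+\nabla S)$.
\end{itemize}

To a product of elementary operators we associate the composition of their maps.
Let $U_1,\dots,U_m$ be products of at most $m$ elementary operators. Let
$q_1,\dots,q_m$ be nonnegative polynomials on $\R^d$ of degree at most $m$, with
coefficients bounded by $R$. Consider the following operator and its classical symbol:
\begin{equation}\label{E:H}
H=\sum_{j=1}^m U_j^*\,q_j(x)\,U_j+\frac{|x|^2+|D|^2}{R},\qquad
a=\sum_{j=1}^m q_j\circ\pi\circ\kappa_{U_j}+\frac{|z|^2}{R}.
\end{equation}
The last term is a weak confinement. The sum may be $p(D)+q(x)$, or
$\sum_j(D_j-A_j(x))^{2k_j}+q(x)$ with polynomial $A_j$. We denote by $\lambda(H)$ the
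infimum of $\ip{Hu}{u}$ over the Schwartz functions of norm one in $L^2(\R^d)$.

\begin{definition}
A {\bf testing box} is a holomorphic map $\chi$ from the unit polydisc of $\C^{2d}$ to
$\C^{2d}$, real at real points, such that $\chi^*\omega=\omega$. For $A\geq1$ we set:
$$\mu_A(a):=\inf\{\max_Q\,a\circ\chi\ \mid\ \chi\text{ is a testing box and }|\chi|\leq R^A\}.$$
\end{definition}

\begin{theorem}\label{T:main}
There is $A_0=A_0(d,m)$ such that for all $A\geq A_0$, $\eps>0$ and
$R\geq R_0(d,m,A,\eps)$, every operator of the form \eqref{E:H} satisfies:
$$R^{-\eps}\mu_A(a)\leq\lambda(H)\leq R^{\eps}\mu_A(a).$$
\end{theorem}

In the semiclassical setting the answer becomes algebraic. Call \emph{real Poisson
valuation} a valuation $v\colon\R[h,x,\xi]\to[0,\infty]$ which satisfies identically:
\begin{equation}\label{E:val}
v(h)=1,\qquad v\Bigl(\sum_i b_i^2\Bigr)=2\min_i v(b_i),\qquad
v(\{b,b'\})\geq v(b)+v(b')-1.
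\end{equation}
Here $\{\cdot,\cdot\}$ is the Poisson bracket in $(x,\xi)$. Denote by $\V$ the set of
these valuations.

\begin{theorem}\label{T:exponent}
Let $p,q$ be nonnegative polynomials on $\R^d$ which grow at least quadratically at
infinity. Then the lowest eigenvalue $\lambda(h)$ of $p(hD)+q(x)$ satisfies:
$$\lim_{h\to0^+}\frac{\log\lambda(h)}{\log h}=\max_{v\in\V}\ v\bigl(p(\xi)+q(x)\bigr).$$
\end{theorem}

Both theorems concern the lowest eigenvalue. We make no claim about the higher ones,
nor about quantizations of arbitrary nonnegative symbols.

Our proof uses no symbolic calculus. We associate to $H$ a function $f$ which is an
exact eigenvector of a product of cutoffs, and we measure its correlation with
semialgebraic wave packets. When a packet is Fourier transformed in \emph{one} variable,
either it follows the classical map up to a small error, or a normalized piece of it
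correlates better with $f$. As correlations are bounded, after finitely many steps we
reach a packet which is classically compatible with all the cutoffs. It gives the
testing box.

Sections~\ref{S:semialg} and \ref{S:packets} are preparatory, and
Section~\ref{S:fourier} contains the main technical step. Theorem~\ref{T:main} is
proved in Sections~\ref{S:lower} and \ref{S:upper}, and Theorem~\ref{T:exponent} in
Section~\ref{S:val}. Earlier work is discussed in Section~\ref{S:lit}.

\section{Semialgebraic and holomorphic functions}\label{S:semialg}

In this section we fix our conventions and we prove two lemmas which produce polydiscs
on which given functions have almost constant size.
\medskip

A semialgebraic set has \emph{complexity} at most $n$ if it is a Boolean combination of
at most $n$ polynomial inequalities of degree at most $n$. The coefficients are
arbitrary. The complexity of a function is that of its graph. We use freely the
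following facts, in which all bounds depend only on the dimensions and on the
complexity of the data (see \cite{BCR 98}):

\begin{itemize}
\item first order constructions and semialgebraic choices have bounded complexity;
\item a semialgebraic function is real analytic outside an algebraic hypersurface of
  bounded degree;
\item if a semialgebraic map has nonzero Jacobian, then its domain is, up to a null
  set, the disjoint union of a bounded number of open semialgebraic sets of bounded
  complexity on which it is injective.
\end{itemize}

Null sets are discarded without mention. The positive constants $C,c$ may depend on all
the fixed parameters, including complexities, but never on $R$ or on the coefficients
of the data. We denote by $\Delta(z,r)$ the complex polydisc of center $z$ and radius
$r$. A holomorphic map is \emph{real} if it is real at real points.

\begin{lemma}\label{L:ext}
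Let $f_1,\dots,f_n$ be real semialgebraic functions of complexity at most $n$ on an
open set $\Omega\subset\R^d$. There is a nonzero real polynomial $Z$ of bounded degree,
vanishing on $\partial\Omega$, with the following property. If $x\in\Omega$ and $Z$ has
no zero in $\Delta(x,r)$, then each $f_i$ extends holomorphically to $\Delta(x,r)$ and:
$$c|f_i(x)|\leq|f_i|\leq C|f_i(x)|\quad\text{on }\Delta(x,r/2).$$
The same holds for the restrictions to the lines parallel to the first axis, with discs
in place of polydiscs.
\end{lemma}

\begin{proof}
Each $f=f_i$ is a root of a squarefree polynomial $P=\sum c_j(x)T^j$. Let $Z$ be the
product of the nonzero coefficients and of the discriminants of these polynomials, and
of a polynomial vanishing on $\partial\Omega$ and at the points where some $f_i$ is not
analytic. On $\Delta(x,r)$ the roots of $P$ are distinct and holomorphic, and $f$ is one
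of them. It vanishes either everywhere or nowhere.

Suppose that it vanishes nowhere. By factoring $c_j$ on the complex lines through $x$,
we see that $|c_j|$ is comparable to $|c_j(x)|$ on $\Delta(x,r/2)$. At each point, the two
largest terms of $\sum c_jf^j$ are comparable. Therefore $\log|f|$ stays at bounded
distance from the finite set of the numbers $(l-j)^{-1}\log|c_j(x)/c_l(x)|$. As its
image is connected, it has bounded oscillation. The proof on a line is identical.
\end{proof}

Notice that \emph{every real cube of side $r$ contains the real part of a polydisc with
real center and of radius $cr$ on which $Z$ does not vanish}. Indeed, by the equivalence of
norms on polynomials of bounded degree, one may center it at a point where $|Z|$ is
maximal on the middle half of the cube.

\begin{lemma}\label{L:doubling}
Fix $A$ and $0<\eta\leq1$. Let $F$ be a real holomorphic vector-valued function on
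$\Delta(0,R^{-\eta})$, with $|F|\leq R^A$ and $|F(0)|\geq R^{-A}$. For large $R$, there is
a real point $z_0\in\overline{\Delta}(0,R^{-2\eta})$ such that:
$$|F-F(z_0)|\leq CR^{-\eta}|F(z_0)|\quad\text{on }\Delta(z_0,R^{-3\eta}).$$
\end{lemma}

\begin{proof}
A Taylor polynomial $P$ of bounded degree approximates $F$ within $R^{-A-1}$ on
$\Delta(0,2R^{-2\eta})$. Let $z_0$ maximize $|P|$ on the real part of
$\overline{\Delta}(0,R^{-2\eta})$. Then $|P(z_0)|\geq R^{-A}$, and the equivalence of norms
gives $|dP|\leq CR^{2\eta}|P(z_0)|$ on $\Delta(0,2R^{-2\eta})$.
\end{proof}

\section{Packets and their cells}\label{S:packets}

In this section we introduce our test functions. Each of them occupies a curved cell of
the phase space. We show that either this cell leads to a testing box, or the packet may
be renormalized.
\medskip

\begin{definition}
A {\bf packet} is a function $\psi=1_\Omega\,\alpha\,e^{i\Phi}$, given together with
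semialgebraic data $(\Omega,\alpha,\Phi,g)$. Here $\Omega\subset\R^d$ is open, $\alpha$ is
complex valued, the maps $\Phi\colon\Omega\to\R$ and $g\colon\Omega\to[-1,1]^d$ are real
analytic, and:
$$\det dg\neq0,\qquad|\alpha|^2\leq|\det dg|.$$
For $K\geq1$, its {\bf $K$-dilated cell} is the set:
$$\Gamma_K(\psi):=\Bigl\{\Bigl(x,\nabla\Phi(x)+\sum_i\sigma_i\nabla g_i(x)\Bigr)\ \Big|\
x\in\Omega,\ |\sigma_i|\leq K\Bigr\}.$$
The packet has {\bf class} $n$ if its data have complexity at most $n$,
$|\det dg|\leq R^n$, and $|z|\leq R^n$ on $\Gamma_1(\psi)$.
\end{definition}

As the fibers of $g$ have bounded cardinality, a packet of class $n$ satisfies:
\begin{equation}\label{E:norm}
\|\psi\|^2\leq\int_\Omega|\det dg|\leq C.
\end{equation}
For fixed $x$, a polynomial $b(z)$ restricts to a polynomial in $\sigma$. Hence, for $b$
of bounded degree:
\begin{equation}\label{E:growth}
\sup_{\Gamma_K(\psi)}|b|\leq CK^{\deg b}\sup_{\Gamma_1(\psi)}|b|.
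\end{equation}
It is essential in what follows that \emph{the exponent in \eqref{E:growth} does not
depend on the class}.

\begin{proposition}\label{P:dichotomy}
Let $\psi$ be a packet of class $n$, let $f\in L^2$ and $R^{-1}\leq r\leq1$. Then one of
the following holds:
\begin{itemize}
\item[a)] there is a packet $\psi'$ of bounded class with
  $|\ip{\psi'}{f}|\geq cr^{-1/2}|\ip{\psi}{f}|$;
\item[b)] there is a testing box $\chi$ with $\chi(Q)\subset\Gamma_{C/r}(\psi)$ and
  $|\chi|\leq C\sup_{\Gamma_{C/r}(\psi)}|z|$.
\end{itemize}
\end{proposition}

\begin{proof}
Split $\Omega$ into a bounded number of open sets $\Omega_l$ on which $g$ is injective.

Suppose first that no $g(\Omega_l)$ contains a cube of side $r$. On $\Omega_l$, the function:
$$e:=(\sqrt d\,r)^{-1}\operatorname{dist}(g,\partial g(\Omega_l))$$
is then bounded by $1$. In the coordinates $g$, its gradient has length $(\sqrt d\,r)^{-1}$
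almost everywhere. Split $\Omega_l$ further, so that on each piece
$|\partial e/\partial g_i|\geq(dr)^{-1}$ for a fixed index $i$. Replacing $g_i$ by $e$
multiplies the Jacobian by this derivative. Therefore $(dr)^{-1/2}\psi$, restricted to the
piece, is a packet whose cell lies in $\Gamma_{2/r}(\psi)$. One of the pieces gives a).

Suppose now that some $g(\Omega_l)$ contains such a cube. Let $X=g^{-1}$ and
$\Xi=\nabla\Phi\circ X$, and let $M$ be the matrix with columns $\nabla g_i\circ X$. By
Lemma~\ref{L:ext}, their entries extend to a polydisc $\Delta(s_0,r')$ with $r'=cr$, on
which they are bounded by $C$ times their moduli at $s_0$. Set:
$$\chi(u,\sigma):=\bigl(X(s),\ \Xi(s)+M(s)\sigma/r'\bigr),\qquad s=s_0+r'u.$$
Then $\chi^*(\xi\cdot dx)=d(\Phi\circ X)+\sigma\cdot du$ at real points. Thus $\chi$ is a
testing box, and it satisfies b).
\end{proof}

\section{Fourier transforms of packets}\label{S:fourier}

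In this section we prove that a piece of the Fourier transform of a packet which lies
$K$ times farther than the classical cell gains a factor $K^{1/2}$ when it is normalized.
\medskip

\begin{proposition}\label{P:fourier}
Fix $n$, $B$ and $\eps>0$. There is $n'$ such that the following holds for large $R$. Let
$U$ be elementary, let $\psi$ be a packet of class $n$, and assume that $\|f\|\leq1$ and
$|\ip{U\psi}{f}|\geq R^{-B}$. Then there exist a packet $\psi'$ of class $n'$ and $K\geq1$
such that:
$$|\ip{\psi'}{f}|\geq R^{-\eps}K^{1/2}|\ip{U\psi}{f}|,\qquad
\Gamma_1(\psi')\subset\kappa_U\bigl(\Gamma_{R^\eps K}(\psi)\bigr).$$
\end{proposition}

\begin{proof}
If $U=e^{iS}$, take $\psi'=U\psi$ and $K=1$. As $\F_j^{-1}$ differs from $\F_j$ by a
reflection, it remains to treat $U=\F_1$. Write $x=(t,w)$ with $t\in\R$, and let $\tau$ be
the variable dual to $t$. If $d=1$, there is no $w$ and the determinants in $w$ equal $1$.
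Set $L:=R^{\eps/10}$. Terms of norm $O(R^{-B-1})$ are called \emph{negligible}. The integer
$N$ is chosen large in terms of $n,B,\eps$.

\medskip
$\bullet$ \emph{We first cut along the $t$-lines.} Apply Lemma~\ref{L:ext} to
$\operatorname{Re}\alpha$, $\operatorname{Im}\alpha$, $g_i$, $\det dg$ and $\partial_t^2\Phi$.
The real parts of the roots of $Z(\cdot,w)$ cut the bounded set $\Omega$ into a bounded
number of bands $\{w\in W,\ t_-(w)<t<t_+(w)\}$, with $t_\pm$ analytic.

On each band, use a fixed Whitney partition of unity of $(0,1)$ in the variable
$(t-t_-)/(t_+-t_-)$, made of piecewise polynomial functions of class $C^{2N}$. Since $\alpha$
and $\Omega$ are bounded by powers of $R$, all but $O(\log R)$ terms have a negligible sum.
The remaining terms have the form $\beta(s)\psi$, where:
$$t=t(s,w)=t_0(w)+\rho(w)s,\qquad w\in W.$$
Here $\beta$ is supported in $[-1/2,1/2]$ and has bounded complexity and bounded $C^{2N}$ norm.
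The Whitney intervals are taken so short that the bounds of Lemma~\ref{L:ext} hold for
complex $|s|\leq2$. From now on, derivatives in $w$ are taken at fixed $s$. Set:
$$\varphi(s,w):=\Phi(t(s,w),w),\qquad\Psi(s,\tau,w):=\varphi(s,w)-\tau\,t(s,w).$$

Let $\Lambda(w):=|\varphi_{ss}(0,w)|$, and split $W$ into two parts. In \emph{Case I},
$\Lambda\leq L$ and we set $g_0:=\varphi_{ss}/L$. In \emph{Case II}, $\Lambda>L$ and we set
$g_0:=1/\varphi_{ss}$. By Cauchy's inequalities, the functions $g_0,\dots,g_d$ and their
$s$-derivatives are $O(1)$ for $|s|\leq1$.

\medskip
$\bullet$ \emph{We put the cell in product form.} We claim that, after splitting $W$ into a
bounded number of parts, there is a semialgebraic $y\colon W\to[-1,1]^{d-1}$ with
$\det dy\neq0$ and:
\begin{equation}\label{E:span}
\nabla_wg_i(s,w)=\sum_l O(1)\,\nabla y_l(w)\qquad(0\leq i\leq d,\ -1\leq s\leq1).
\end{equation}
The vectors on the left span $\R^{d-1}$, because $dg$ is invertible. Choose among them,
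semialgebraically in $w$, vectors $\nabla_wg_{i_l}(s_l(w),w)$, $1\leq l\leq d-1$, whose
determinant has maximal modulus. We may assume that the indices $i_l$ are constant and
that the $s_l$ are analytic. By Cramer's rule, all the other vectors are combinations of
these with coefficients bounded by $1$. Moreover:
$$\nabla_wg_{i_l}(s_l(w),w)=\nabla\bigl[g_{i_l}(s_l(w),w)\bigr]-O(1)\,\nabla s_l(w).$$
Among the $2(d-1)$ bounded functions differentiated on the right, choose $d-1$ whose
Jacobian has maximal modulus. Dividing them by a constant, we get $y$.

By \eqref{E:span}, we have $dg=T\cdot(ds,dy)$ with a bounded matrix $T$. Its determinant is
comparable in modulus to $1/\nu(w)$, where:
$$\nu(w):=\frac{|\det dy(w)|}{\rho(w)\,|\det dg(t_0(w),w)|}\geq c.$$
Hence $T^{-1}=O(\nu)$. Furthermore:
\begin{equation}\label{E:amp}
|\partial_s^j(\beta\alpha)|^2\leq C\,\frac{|\det dy|}{\rho\,\nu}\quad(j\leq2N),\qquad
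\int_W|\det dy|\,dw\leq C.
\end{equation}
In particular, the part where $\nu>R^{2B+4}$ is negligible. Split the rest of $W$ into
$O(\log R)$ sets on which $\nu$ is comparable to a constant $K\geq1$.

We have cut $\psi$ into $O(\log^2R)$ pieces. Fix one of them, $\psi_1$, such that
$|\ip{\F_1\psi_1}{f}|\geq L^{-1}|\ip{\F_1\psi}{f}|$. The covector
$d\varphi+\sigma\,ds+\theta\cdot dy$ equals $\tau\,dt+(\Psi_w+\theta\cdot\nabla y)\cdot dw$,
where $\tau$ is defined by $\Psi_s=-\sigma$. As $T^{-1}=O(K)$, for every $M\geq1$ we get:
\begin{equation}\label{E:incell}
\bigl(t(s,w),w;\ \tau,\Psi_w+\theta\cdot\nabla y\bigr)\in\Gamma_{CKM}(\psi)
\quad\text{if }|s|\leq1,\ |\Psi_s|\leq M,\ |\theta|\leq M.
\end{equation}

\medskip
$\bullet$ \emph{We compute the transform.} We have:
$$\F_1\psi_1(\tau,w)=(2\pi)^{-1/2}\rho\int\beta\alpha\,e^{i\Psi}\,ds.$$
Set $u:=\Psi_s(0,\tau,w)$, so that $|d\tau|=|du|/\rho$ for fixed $w$.

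In Case I, the $s$-derivatives of $\Psi$ of order at least two are $O(L)$. If
$|u|\geq L^2$, integration by parts gains the factor $|u|^{-N}$. By \eqref{E:amp}, this region
is negligible. On the region $|u|<L^2$, we view the integral as an average over
$s\in[-1/2,1/2]$. We fix a constant value $s=s_0$ for which the integrand has at least the
same correlation with $f$ as the average. We set $e:=\Psi_s(s_0,\tau,w)/(2L^2)$.

In Case II, $|\varphi_{ss}|$ is comparable to $\Lambda$ and the higher derivatives are
$O(\Lambda)$. If $\Psi$ has no critical point in $[-3/4,3/4]$, integration by parts gains the
factor $(\Lambda+|u|)^{-N}$. Otherwise $|u|\leq C\Lambda$ and the critical point $s_0(\tau,w)$
is unique. The stationary phase formula \cite[Theorem 7.7.5]{H 83} then writes the integral
as $e^{i\Psi(s_0,\tau,w)}$ times a semialgebraic combination of derivatives of $\beta\alpha$ at
$s_0$, with coefficients $O(\Lambda^{-1/2})$, plus a remainder
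$O(\Lambda^{-N}\|\beta\alpha\|_{C^{2N}})$. By \eqref{E:amp}, these errors have squared norm
$O(L^{1-2N})$, hence are negligible. We keep the main term, on the region $|s_0|<1/2$, and we
set $e:=s_0(\tau,w)$.

In both cases we are left with a function $\alpha'e^{i\Phi'}$ with semialgebraic data, where
$\Phi'=\Psi(s_0,\tau,w)$. The map $g':=(e,y)$ takes its values in $[-1,1]^d$. We have
$|\partial_\tau e|=\rho/(2L^2)$ in Case I and $|\partial_\tau e|=\rho/|\varphi_{ss}|$ in Case II.
Thus \eqref{E:amp} gives:
$$|\alpha'|^2\leq CL^2K^{-1}|\det dg'|.$$
Therefore $\psi':=cL^{-1}K^{1/2}\alpha'e^{i\Phi'}$ is a packet with the required correlation.

\medskip
$\bullet$ \emph{Finally, we locate its cell.} Consider a covector
$d\Phi'+\sigma\,de+\theta\cdot dy$ with $|\sigma|,|\theta_l|\leq1$. Set $\delta:=\sigma/(2L^2)$ in
Case I and $\delta:=-\sigma/\varphi_{ss}(s_0,w)$ in Case II. In Case II we have
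$\Psi_s(s_0)=0$, which gives $de=-(\Psi_{s\tau}\,d\tau+\Psi_{sw}\cdot dw)/\varphi_{ss}$. Hence,
in both cases, the covector equals:
$$-t(s_0+\delta,w)\,d\tau+\bigl(\Psi_w(s_0)+\delta\,\Psi_{sw}(s_0)+\theta\cdot\nabla y\bigr)\cdot dw.$$
Now $\Psi_{ssw}=\nabla_w\varphi_{ss}$ is equal to $L\nabla_wg_0$ in Case I and to
$-\varphi_{ss}^2\nabla_wg_0$ in Case II. By Taylor's formula and \eqref{E:span}:
$$\Psi_w(s_0)+\delta\,\Psi_{sw}(s_0)=\Psi_w(s_0+\delta)+\sum_lO(1)\,\nabla y_l.$$
Moreover, $|s_0+\delta|\leq1$ and $|\Psi_s(s_0+\delta)|\leq2L^2$. Applying \eqref{E:incell} at
$s=s_0+\delta$, we get $\Gamma_1(\psi')\subset\kappa_U(\Gamma_{CKL^2}(\psi))$. Since
$K\leq CR^{2B+4}$ and $|\det dg'|\leq C\rho^2K\sup|\det dg|$, the class of $\psi'$ is bounded.
\end{proof}

Set $\ell:=2(m+2)(2m+1)$. \emph{In the rest of the paper, $k=k(d,m)$ denotes a bound for the
orders of the differential operators $U_j^*q_jU_j$, and for the degrees of all the polynomials
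$q\circ\pi\circ\kappa$, where $\deg q\leq m$ and $\kappa$ is a composition of at most $\ell$
elementary maps.}

\begin{corollary}\label{C:chain}
Fix $n$, $B$ and $0<\delta\leq1$, and let $R$ be large. Let $V=V_\ell\cdots V_1$, where each
factor is either elementary, or the multiplication by the indicator function of a set of
complexity at most $n$. Let $\kappa_i$ be the composition of the maps of the elementary factors
$V_j$ with $j>i$. If $\psi$ has class $n$, $\|f\|\leq1$ and $|\ip{V\psi}{f}|\geq R^{-B}$, then
there exist a packet $\psi'$ of bounded class and $K\geq1$ with:
$$|\ip{\psi'}{f}|\geq R^{-\delta}K^{1/2}|\ip{V\psi}{f}|,$$
such that every polynomial $q(x)$ of degree at most $m$ satisfies:
\begin{itemize}
\item[(i)] $\sup_{\Gamma_1(\psi')}|q\circ\pi|\leq(R^\delta K)^k\sup_{\Gamma_1(\psi)}|q\circ\pi\circ\kappa_0|$;
\item[(ii)] $\sup_{\Gamma_1(\psi')}|q\circ\pi\circ\kappa_i^{-1}|\leq(R^\delta K)^k\sup_G|q|$
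  whenever $V_i=1_G$.
\end{itemize}
\end{corollary}

\begin{proof}
Treat the factors in turn, testing at step $i$ against $V_{i+1}^*\cdots V_\ell^*f$. For an
indicator function, restrict the packet: its new cell is contained in the old one and in
$\pi^{-1}(G)$. For an elementary factor, apply Proposition~\ref{P:fourier} with
$\eps=\delta/(2\ell)$, then \eqref{E:growth}. Let $K$ be the product of the numbers obtained.
\end{proof}

\section{The lower bound}\label{S:lower}

In this section we construct a testing box starting from a function of low energy. This proves
the first inequality of Theorem~\ref{T:main}.
\medskip

We view $|x|^2/R$ and $|D|^2/R$ as two more terms $U_j^*q_jU_j$ of \eqref{E:H}, with indices
$j=-1$ and $j=0$. Write $\lambda=\lambda(H)$. Comparing with the harmonic oscillator and testing
on a Gaussian, we get:
\begin{equation}\label{E:apriori}
R^{-1}\leq\lambda\leq R^{A_1},\qquad A_1=A_1(d,m).
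\end{equation}
Set $E:=8(m+2)^2\lambda$, and consider the orthogonal projections and their product:
$$\Pi_j:=U_j^*\,1_{\{q_j\leq E\}}\,U_j,\qquad T:=\Pi_m\cdots\Pi_0\Pi_{-1}.$$

\begin{lemma}\label{L:start}
There exist a unit vector $f$ with $T^*Tf=\vartheta f$ and $\vartheta\geq1/4$, and a packet
$\psi_0$ with $|\ip{\psi_0}{f}|\geq R^{-B_0}$. The number $B_0$ and the class of $\psi_0$ depend
only on $d$ and $m$.
\end{lemma}

\begin{proof}
Choose a unit vector $u$ with $\ip{Hu}{u}\leq2\lambda$. Then $\|u-\Pi_ju\|^2\leq2\lambda/E$ for
all $j$, so that $\|u-Tu\|\leq1/2$ and $\|T\|\geq1/2$. The operator $\Pi_0\Pi_{-1}$ is
Hilbert--Schmidt. Hence $T$ is compact, which gives $f$.

Let $G$ be the ball of radius $\sqrt{RE}\geq1$ centered at $0$. As $T^*$ begins with
$\Pi_{-1}\Pi_0$, we have $f=1_Gf_1$, where $\|f_1\|\leq4$ and the Fourier transform of $f_1$ is
supported in $G$. By \eqref{E:apriori}, the gradient of $f_1$ is bounded by a fixed power of $R$,
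whereas $|f_1(x_0)|\geq|G|^{-1/2}$ at some $x_0\in G$. Hence there is a cube $I\subset G$, whose
side is a fixed power of $R^{-1}$, on which $|f_1-f_1(x_0)|\leq|f_1(x_0)|/2$. Take
$\psi_0=|I|^{-1/2}1_I$, with $\Phi=0$ and $g$ affine.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T:main}]
Fix $0<\eta\leq1/(4k)$. Let $\psi$ be a packet of bounded class with
$|\ip{\psi}{f}|\geq R^{-B_0}$. We have $\ip{T^*T\psi}{f}=\vartheta\ip{\psi}{f}$. Apply
Corollary~\ref{C:chain} to $V=T^*T$, with $\delta=\eta/8$. The maps of the elementary factors
which follow an occurrence of $1_{\{q_j\leq E\}}$ compose to $\kappa_{U_j}^{-1}$. Thus we get a
packet $\psi'$ and $K\geq1$ such that:
\begin{equation}\label{E:round}
|\ip{\psi'}{f}|\geq\tfrac14R^{-\eta/8}K^{1/2}|\ip{\psi}{f}|,\qquad
\sup_{\Gamma_1(\psi')}a\leq(m+2)(R^{\eta/8}K)^kE.
\end{equation}
If $K<R^\eta$, apply Proposition~\ref{P:dichotomy} to $\psi'$ with $r=R^{-\eta}$.

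If $K\geq R^\eta$, or if alternative a) holds, we have found a packet whose correlation with $f$ is
at least $R^{\eta/4}|\ip{\psi}{f}|$. In that case we start again from this packet.

Begin with $\psi_0$, and allow $\lceil4(B_0+1)/\eta\rceil$ repetitions. This number is fixed in
advance, so the classes of all the packets are bounded independently of $R$. If the correlation
increased each time, it would reach $R$, contradicting \eqref{E:norm} for large $R$. Therefore, at
some step, $K<R^\eta$ and alternative b) holds. By \eqref{E:growth} and \eqref{E:round}:
$$a\leq R^{3k\eta}\lambda\quad\text{on }\Gamma_{C/r}(\psi').$$
On this set we also have $|z|^2\leq Ra\leq R^{A_1+2}$. The box given by b) shows that
$\mu_A(a)\leq R^{3k\eta}\lambda$ for $A\geq A_0:=A_1+2$. As $\eta$ is arbitrarily small and $k$ does
not depend on it, the proof is complete.
\end{proof}

\section{The upper bound}\label{S:upper}

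In this section we go in the opposite direction. A testing box gives a packet, and the results of
Section~\ref{S:fourier} allow us to bound its energy.
\medskip

\begin{lemma}\label{L:leak}
Fix $n$ and $0<\eta\leq1$. Let $\psi$ be a packet of class $n$ such that $a\leq M$ on
$\Gamma_1(\psi)$. Then, for large $R$ and for all $j$:
$$\bigl\|1_{\{q_j>R^{6k\eta}M\}}\,U_j\psi\bigr\|\leq R^{-\eta}.$$
\end{lemma}

\begin{proof}
Otherwise, normalize this function to get $f$, and apply Corollary~\ref{C:chain} to $V=U_j$ with
$\delta=\eta$. We get $|\ip{\psi'}{f}|\geq R^{-2\eta}K^{1/2}$, hence $K\leq CR^{4\eta}$ by
\eqref{E:norm}. By part (i), $q_j\leq R^{6k\eta}M$ on the domain of $\psi'$. Then
$\ip{\psi'}{f}=0$, a contradiction.
\end{proof}

\begin{proposition}\label{P:energy}
Fix $n$ and $\eps>0$. Let $\psi$ be a packet of class $n$ for which $g$ is a diffeomorphism onto
$(-1,1)^d$, and assume that $a\leq M$ on $\Gamma_1(\psi)$. Then $\lambda\leq R^\eps M$ for large $R$.
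\end{proposition}

\begin{proof}
For a function $b(s)$ on the cube, set $\psi_b:=|\det dg|^{1/2}e^{i\Phi}\,b\circ g$, so that
$\|\psi_b\|=\|b\|$. Fix $j$. We have $U_j^*q_jU_j\psi_b=\psi_{Pb}$, where
$P=\sum_{|\gamma|\leq k}c_\gamma(s)\partial^\gamma$ has semialgebraic coefficients of bounded
complexity. By Lemma~\ref{L:ext}, there is a cube $I$ of side $c$, the same for all $j$, on which
each $|c_\gamma|$ is comparable to a constant. Set $\Theta:=\max_\gamma\sup_I|c_\gamma|$.

Let $\beta$ be a piecewise polynomial bump of class $C^{k+1}$, compactly supported in $I$ and equal
to $1$ on its middle half. Set $b_\gamma:=\beta s^\gamma$ for $|\gamma|\leq k$. By induction on
$|\gamma|$, on the middle half of $I$ the $c_\gamma$ are combinations of the functions $Pb_{\gamma'}$
with bounded coefficients. Hence:
$$\Theta\leq C\max_\gamma\|Pb_\gamma\|.$$
If $\Theta\neq0$, then $c\,\Theta^{-1}\psi_{Pb_\gamma}$ is a packet of bounded class with the same cell
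as $\psi$. Estimate the function $U_j\psi_{Pb_\gamma}=q_jU_j\psi_{b_\gamma}$ directly on the set
$\{q_j\leq R^{6k\eta}M\}$, and by Lemma~\ref{L:leak} on its complement. We get:
$$\Theta\leq CR^{6k\eta}M+CR^{-\eta}\Theta.$$
The last term is absorbed for large $R$. Summing over $j$, we find
$\|H\psi_\beta\|\leq CR^{6k\eta}M$, whereas $\|\psi_\beta\|\geq c$. It remains to mollify $\psi_\beta$
and to take $\eta$ small.
\end{proof}

The next statement contains the upper bound in Theorem~\ref{T:main}. We allow a smaller polydisc in
view of Section~\ref{S:val}.

\begin{proposition}\label{P:box}
Fix $A$ and $0<\eta\leq1/(30k)$. Let $\chi$ be a real holomorphic canonical map on
$\Delta(0,R^{-\eta})$ such that $|\chi|\leq R^A$, and $a\circ\chi\leq M$ at real points. Then
$\lambda\leq R^{14k\eta}M$ for large $R$.
\end{proposition}

\begin{proof}
Write $\chi=(X,\Xi)$. On $\Delta(0,R^{-2\eta})$, the matrix $d\chi$ is bounded by a fixed power of $R$.
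So is its inverse, as it is symplectic. Thus Lemma~\ref{L:doubling} applies, with $2\eta$, to the
vector of maximal minors of $dX$. It gives a point $z_0$ and the radius $\rho:=R^{-6\eta}$.

The kernel of $dX(z_0)$ is Lagrangian. After a translation and an orthogonal symplectic change of
coordinates, we may assume that $z_0=0$ and that this kernel is $\{s=0\}$ in canonical coordinates
$(s,\sigma)$. The only nonzero minor at $0$ is then $\det X_s$. By Cramer's rule, on $\Delta(0,c\rho)$
the matrix $X_s$ is invertible and $X_s^{-1}X_\sigma=O(R^{-\eta})$. The fibers of $X$ are therefore
graphs of small slope over the $\sigma$-plane. Following them to $\{\sigma=0\}$, we get on a polydisc of
radius comparable to $\rho$ a real holomorphic map $G=O(\rho)$ such that:
$$X=Y\circ G,\qquad G(s,0)=s,\qquad Y(s):=X(s,0).$$
By Cauchy's inequalities, $dG=O(1)$ on half of this polydisc.

Let $s,\theta$ be real, with $|s|,|\theta|\leq c\rho$ for a small $c$, and set
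$l:={}^tdY(s)^{-1}\theta$. The Hamiltonian trajectory of $l\cdot X$ through $(s,0)$ preserves $X$,
hence $G$. Along it we have $d(l\cdot X)=\theta\cdot dG$, so its speed is $O(|\theta|)$ and it exists
for all times in $[-1,1]$. Its image by $\chi$ is a trajectory of $l\cdot x$, along which $\xi$ is
translated by multiples of $l$. As $\{\sigma=0\}$ is Lagrangian, we may write $\Xi(s,0)\cdot dY=dS$.
We conclude that:
\begin{equation}\label{E:flat}
a\Bigl(Y(s),\ {}^tdY(s)^{-1}\bigl(\nabla S(s)+\theta\bigr)\Bigr)\leq M\qquad(|s|,|\theta|\leq c\rho).
\end{equation}

The maps $Y$ and $S$ are holomorphic and bounded by a fixed power of $R$ on a polydisc of radius
$cR^{-\eta}$. For $|s|\leq c\rho$, the matrix $dY^{-1}$ is also bounded by a fixed power of $R$. Replace
$Y$ and $S$ by their Taylor polynomials of sufficiently large fixed degree. Then \eqref{E:flat} remains
true with $M+R^{-2}$ in place of $M$. By Section~\ref{S:semialg}, the polynomial map $Y$ is injective on
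a subcube $I$ of side $c\rho$.

Consider the packet with $\Omega=Y(I)$, $\Phi=S\circ Y^{-1}$ and $\alpha=|\det dg|^{1/2}$, where $g$ is
$Y^{-1}$ followed by the rescaling of $I$ onto $(-1,1)^d$. It has bounded class, and its cell corresponds
to $|\theta|\leq C/\rho$. As $a$ has degree at most $k$, it is bounded there by $C\rho^{-2k}(M+R^{-2})$.
Proposition~\ref{P:energy} gives $\lambda\leq R^{13k\eta}(M+R^{-2})$. By \eqref{E:apriori}, the second
term is absorbed by the left hand side.
\end{proof}

\begin{remark}
With our definition of testing boxes, some loss in Theorem~\ref{T:main} is necessary. For $d=1$ and
$N=\log R$, the map:
$$(u,\sigma)\longmapsto\sqrt{2(2+\sigma)/N}\ (\sin Nu,\ \cos Nu)$$
is a testing box bounded by $R$, on whose real part $x^2+\xi^2=O(1/\log R)$.
\end{remark}

\section{Poisson valuations}\label{S:val}

In this section we prove Theorem~\ref{T:exponent}. Families of testing boxes give valuations by passing
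to orders of vanishing. The converse relies on a quantitative form of Darboux's theorem.
\medskip

For the topology of pointwise convergence, the valuations of a ring with values in $[0,\infty]$ form a
compact space \cite[Section 5]{PS 13}. The conditions \eqref{E:val} are closed, so $\V$ is compact. It
contains the monomial valuations with $v(h)=1$ and $v(x_j)+v(\xi_j)\leq1$.

Every $v\in\V$ is trivial on $\R$. Taking brackets with the coordinates, we see that:
$$v(\partial b/\partial z_j)\geq v(b)-1.$$
Some derivative of a nonzero $b$ is a nonzero polynomial in $h$ alone. Therefore $v(b)<\infty$, and $v$
extends to the field $\mathbb K:=\R(h,x,\xi)$, where it still satisfies \eqref{E:val}. In particular, the
number $\gamma:=\max_{v\in\V}v(p+q)$ exists and is finite.

\begin{lemma}\label{L:darboux}
Fix $A$ and a sufficiently small $\eta>0$. Let $\varpi$ be a real holomorphic symplectic form on
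$\Delta(0,R^{-\eta})\subset\C^{2d}$ whose matrix satisfies $|\varpi|\leq R^A$ and
$|\varpi^{-1}|\leq R^\eta$. For large $R$, there is a real holomorphic map
$\Delta(0,R^{-8^d\eta})\to\Delta(0,R^{-\eta})$ which pulls $\varpi$ back to $\omega$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:doubling} to the Poisson tensor of $\varpi$, and rescale $\Delta(z_0,R^{-3\eta})$ to the
unit polydisc. After permuting the coordinates $u_i$, the tensor becomes $\varrho P$, where
$0<\varrho\leq R^{7\eta}$, $|P|\leq C$ and $|P^{12}-1|\leq1/2$.

We perform the usual first step of the proof of Darboux's theorem for $P$. Let $t$ be the time along the
Hamiltonian flow of $u_1$, measured from $\{u_2=0\}$. The flows of $u_1$ and $t$ commute. Applying them to
$\{u_1=u_2=0\}$, we get coordinates $(u_1,t,u')$ in which $P=\partial_{u_1}\wedge\partial_t+P'(u')$. By the
bounds on $P$ and Cauchy's inequalities, these coordinates range over a polydisc of radius $c$, and the
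change of coordinates and its inverse have bounded derivatives.

The pair $(t,u_1/\varrho)$ is canonical for $\varrho P$ and ranges over a bidisc of radius at least
$cR^{-7\eta}$. The tensor $\varrho P'$ satisfies the hypotheses in dimension $2d-2$, with $8\eta$ and a
larger $A$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:exponent}]
Set $R:=h^{-B}$ with $B:=\gamma+10$, and:
$$H:=p(hD)+q(x)+R^{-1}(|x|^2+|D|^2).$$
As $|x|^2\leq C(1+q)$ and $|\xi|^2\leq C(1+p)$, we have for small $h$:
\begin{equation}\label{E:compare}
\lambda(h)\leq\lambda(H)\leq2\lambda(h)+Ch^{B-2}.
\end{equation}

\medskip
$\bullet$ \emph{The upper limit is at most $\gamma$.} Otherwise, $\lambda(h)\leq h^{\gamma'}$ along a
sequence $h\to0$, for some $\gamma'\in(\gamma,\gamma+1)$. Fix $0<\eps<\gamma'$. Take the boxes given by
Theorem~\ref{T:main} and \eqref{E:compare}, and compose them with $(x,\xi)\mapsto(x,h\xi)$. We get real
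holomorphic maps $\chi_h$ on the unit polydisc, bounded by a fixed power of $h^{-1}$, such that:
$$(p+q)\circ\chi_h\leq h^{\gamma'-\eps}\ \text{ on }Q,\qquad
\{b,b'\}\circ\chi_h=h^{-1}\{b\circ\chi_h,\,b'\circ\chi_h\}.$$
In particular, $\chi_h(Q)$ stays bounded. Let $Q_h:=[-h^\eps,h^\eps]^{2d}$. Along an ultrafilter on our
sequence which converges to $0$, define for $b\in\R[h,x,\xi]$:
$$v_\eps(b):=\lim\frac{\log\sup_{Q_h}|b(h,\chi_h)|}{\log h}\in[0,\infty].$$
For every $M$, the function $b(h,\chi_h)$ is within $O(h^M)$ of a polynomial of bounded degree in
$C^1(Q_h)$. For polynomials of bounded degree, the suprema on $Q_h$ satisfy:
$$\sup|PP'|\geq c\sup|P|\sup|P'|,\qquad\sup|\nabla P|\leq Ch^{-\eps}\sup|P|.$$
Hence $v_\eps$ is a valuation. It satisfies \eqref{E:val}, with $-1-2\eps$ in place of $-1$ in the last
condition, and $v_\eps(p+q)\geq\gamma'-\eps$. A cluster point of the $v_\eps$ as $\eps\to0$ belongs to $\V$.
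This contradicts the definition of $\gamma$.

\medskip
$\bullet$ \emph{The lower limit is at least $\gamma$.} Let $v\in\V$ satisfy $v(p+q)=\gamma$. Fix rational
numbers $\gamma_1<\gamma$ and $\eps>0$, with $\eps$ small. For $t\in(\mathbb K^*)^{2d}$, set:
$$J(t):=\det\bigl(t_i^{-1}\,\partial t_i/\partial z_j\bigr),\qquad P^{ij}:=\frac{\{t_i,t_j\}}{t_it_j}.$$
We have $v(P^{ij})\geq-1$ and $J(t)^2=\det P$, so that $v(J(t))\geq-d$. Choose $t$ such that $v(J(t))$ is
within $\eps$ of its infimum. Let $\partial_i$ be the commuting $\R(h)$-derivations of $\mathbb K$ defined
by $\partial_it_j=\delta_{ij}t_j$. Replacing $t_i$ by $b\neq0$ multiplies $J(t)$ by $\partial_ib/b$.
Therefore:
$$v(\partial_ib)\geq v(b)-\eps\qquad(b\in\mathbb K).$$
Consider the ring morphism $b\mapsto\hat b:=\sum_\nu(\partial^\nu b)\,u^\nu/\nu!$ from $\mathbb K$ to
$\mathbb K[[u]]$. The coefficient of $u^\nu$ has value at least $v(b)-\eps|\nu|$. By the chain rule, the
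Poisson tensor of the formal form $\hat z^*\omega$ is $\hat P$.

By \eqref{E:val}, the residue field of $v$ is formally real. By the Baer--Krull theorem
\cite[Section 10.1]{BCR 98}, $\mathbb K$ has an ordering for which the valuation ring is convex. Composing
$v$ with $h\mapsto-h$ at the outset if necessary, we may assume that $h>0$. Let $\mathbb F$ be the real
closure of $\mathbb K$. For rational $r$, the inequality $v(b)>r$ implies $|b|<h^r$ in $\mathbb F$.

Let $\zeta$ be the truncation of $\hat z$ at a large degree $N$, and let $W$ be the matrix of
$\zeta^*\omega$. We claim that, for $u\in\mathbb F[i]^{2d}$ with $|u_j|\leq h^{2\eps}$:
\begin{equation}\label{E:transfer}
|\zeta|\leq h^{-\eps},\qquad|(p+q)\circ\zeta|\leq h^{\gamma_1},\qquad|W^{-1}|\leq h^{-1-\eps}.
\end{equation}
The first bound holds because $v(z_j)\geq0$. The polynomial $(p+q)\circ\zeta$ agrees with $\widehat{p+q}$ up
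to degree $N$, and its higher coefficients have value at least $-\eps|\nu|$. This gives the second bound
when $\eps N>\gamma$. Likewise, the product of $W$ with the truncation of $\hat P$ equals $\pm\mathrm{Id}$
plus terms of degree $|\nu|\geq N$, whose coefficients have value at least $-1-\eps(|\nu|+2)$. For large $N$
these terms are infinitesimal on our polydisc, which gives the third bound.

The existence of a polynomial map $\zeta$ of degree at most $N$ satisfying \eqref{E:transfer} is a first
order condition on $h$, with real parameters. It holds for a positive infinitesimal $h$. By elimination of
quantifiers, it holds over $\R$ for all sufficiently small $h>0$.

For such an $h$, compose $u\mapsto\zeta(h^{2\eps}u)$ with $(x,\xi)\mapsto(x,\xi/h)$. This map is bounded by
$h^{-2}$ on the unit polydisc, and $a\leq2h^{\gamma_1}$ on the image of the real points. It pulls $\omega$
back to a form whose inverse is bounded by $h^{-5\eps}$. Lemma~\ref{L:darboux} and Proposition~\ref{P:box}
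give $\lambda(H)\leq h^{\gamma_1-C'\eps}$, where $C'$ depends only on $d$ and on the degrees of $p$ and $q$.
We conclude by \eqref{E:compare}, letting $\eps\to0$ and $\gamma_1\to\gamma$.
\end{proof}

\begin{example}
Let $d\geq2$, $b=|\xi|^2-1$, $b'=|x|^2-1$, and take $p=b^{2l}$, $q=b'^{\,2l}$. We have
$\{b,\{b,b'\}\}=8(b+1)$. If $v(b)>0$, then \eqref{E:val} gives $2v(b)+v(b')\leq2$. Hence $\gamma\leq4l/3$.

Let $r=|x|$, let $\varrho$ be the radial momentum, and let $I$ be the length of the angular momentum, so that
$|\xi|^2=\varrho^2+I^2/r^2$. Near a point where $r=I=1$ and $\varrho=0$, the functions $r-1$, $\varrho$, $I-1$
are part of a system of analytic canonical coordinates. Give them the weights $2/3$, $1/3$, $2/3$, and give the
other coordinates the weight $1/3$. The associated monomial valuation belongs to $\V$ and shows that
$\gamma=4l/3$. For $l\geq2$, the eigenvalue lies far below $h^2$.
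\end{example}

\section{Comparison with earlier work}\label{S:lit}

In this section we say what was known, what we have borrowed, and what remains open.
\medskip

The SAK principle, and the idea of testing a symbol on canonical images of a cube, are due to Fefferman and
Phong (\cite{FP 79}, \cite{FP 81}, \cite{F 83}). For $-\Delta+q(x)$ with $q$ a nonnegative polynomial, their
results have no loss and also count the eigenvalues. In that case Theorem~\ref{T:main} adds nothing. Lerner
and Nourrigat \cite{LN 90} studied further lower bounds for pseudodifferential operators. The version of the
principle which compares two operators was proved by H\'erau \cite{He 00} for symbols of order two in one
variable, and Mustapha \cite{M 06} gave a version for subelliptic operators. Nicola \cite{N 24} treats
anti-Wick quantizations, a different class of operators.

The relation between lower bounds and iterated Poisson brackets, which underlies \eqref{E:val}, is classical
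for sums of squares of first order operators (see \cite{BCN 82}). Uncertainty inequalities for special pairs of
degenerate polynomials were proved by Shubin, Vakilian and Wolff \cite{SVW 98}. We know of no earlier result
which determines the size of the lowest eigenvalue for arbitrary $p$ and $q$. The new ingredients are
Proposition~\ref{P:fourier} and its use in Section~\ref{S:lower}.

The iteration of Section~\ref{S:lower} follows the pattern of the increment arguments of additive
combinatorics. Uniform semialgebraic decompositions have been applied to oscillatory integrals before, for
instance in \cite{BGZZ 21}. From the paper of Popescu-Pampu and Stepanov \cite{PS 13} we use the compactness of
the space of ring valuations with values in $[0,\infty]$. Discrete valuations satisfying the last condition of
\eqref{E:val} were introduced, for algebraic purposes, by Huang, Tang, Wang and Zhang (\cite{HTWZ 23}; see also
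\cite[Section 3]{GZ 26}). A similar inequality appears in the work of March\'e and Simon \cite{MS 21} on
character varieties.

\medskip
Our method leaves two questions unanswered.

\begin{problem}
For the operators \eqref{E:H}, is the number of eigenvalues below $E$ given, up to factors $R^\eps$ in the
count and in the energy, by the volume of the union of the testing boxes on which $a\leq E$?
\end{problem}

\begin{problem}
Is the exponent of Theorem~\ref{T:exponent} always rational?
\end{problem}

\end{document}
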